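# The Arveson–Douglas problem on strongly pseudoconvex domains and bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a smoothly bounded strongly pseudoconvex domain, consider a Bergman submodule generated by finitely many functions holomorphic near the closure. We prove that its quotient is $p$-essentially normal for every $p$ larger than the dimension of the zero set. No smoothness, reducedness or transversality is assumed. On an arbitrary bounded symmetric domain we determine which polynomial ideals give essentially normal weighted Bergman quotients. A homogeneous ideal does so exactly when each boundary face contains at most one of its zeros, counted with multiplicity. Both results follow from a local formula for the quotient norm.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded domain and $d\mu=w\,dV$ a finite measure with continuous positive density. Let $P$ be the orthogonal projection of $L^2=L^2(\mu;\mathbb C^k)$ onto its holomorphic subspace $A^2$. Given $f_1,\dots,f_l\in\mathcal O(\bar\Omega)^k$, put
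$$M=\overline{\textstyle\sum_i\mathcal O(\bar\Omega)f_i},\qquad Q=A^2\ominus M,\qquad S_\varphi=P_Q\,\varphi|_Q .$$
Let $\mathcal F\subset\mathcal O^k$ be the sheaf generated by the $f_i$, and let $Z$ be the set where they fail to span $\mathbb C^k$. If $\Omega$ is convex and the $f_i$ generate an ideal $I\subset\mathbb C[z]$, then $M=\bar I$ and $Z$ is the zero set of $I$.

The module $Q$ is *essentially normal* if all $[S_{z_i},S_{z_j}^*]$ are compact. It is *$p$-essentially normal* if they lie in the Schatten class $\mathcal S_p$. Arveson [3] and Douglas [12] conjectured $p$-essential normality for homogeneous quotients on the ball, with Douglas proposing the range $p>\dim Z$.

### Previous results

**The ball.** Bruce and Dor-On [5] and Ding, Fang and Tang [10] proved the homogeneous conjecture in November 2026. The preprint [27], which I know only by its title, concerns polynomial submodules of the Drury–Arveson shift. I make no priority claim for polynomial ideals on the ball.

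**Analytic generators.** Douglas, Guo and Y. Wang [13] treated principal submodules on strongly pseudoconvex domains, for $p>n$. Varieties that are smooth at the boundary and transversal to it were studied in [14, 15, 16], and Ding [9] obtained the range $p>\dim Z$ for them. Y. Wang [25] unified and extended many of the known cases under a division hypothesis.

**Higher rank.** Here $A^2$ itself is not essentially normal, and the problem is to decide which quotients are. For Hardy spaces, P. Wang and Zhao [24] answered this for homogeneous ideals on the polydisc. Guo, P. Wang and Zhu [20] answered it for all polynomial ideals on the bidisc. On irreducible domains, particular examples were found by Upmeier and K. Wang [23] and by Zhang [26], and Ding [8] proved invariance under automorphisms.

### New results

**Theorem A.** *Let $\Omega$ be strongly pseudoconvex with $C^\infty$ boundary, and let $\mu$ be Lebesgue measure. Let $f_1,\dots,f_l\in\mathcal O(\bar\Omega)^k$ be arbitrary, with $d=\dim_{\mathbb C}(Z\cap\Omega)\ge0$. Then for all Lipschitz functions $\varphi,\psi$ on $\bar\Omega$,*
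$$[P_Q,\varphi]\in\mathcal S_{2p}\quad\text{and}\quad[S_\varphi,S_\psi]\in\mathcal S_p\qquad\text{for every }p>d .$$
*The same holds for $M$ in place of $Q$ when $p>n$.*

Linear sections of the ball of dimension $d\ge2$ show that the range is optimal, even for $[S_{z_i},S_{z_j}^*]$.

Now let $\Omega$ be a bounded symmetric domain, possibly reducible, realized as the unit ball of its spectral norm. Let $\Delta_i$ be the Jordan determinants of its irreducible factors, and take
$$w(z)=\prod_i\Delta_i(z,z)^{\gamma_i},\qquad\gamma_i>-1 .$$
Let $\beta$ be the Kobayashi distance. The boundary is the disjoint union of its holomorphic arc components, which we call *faces*. Each face is a convex domain in a complex affine subspace, possibly a point [21, §6].

**Theorem B.** *Let $I\subset\mathbb C[z]$ be any ideal and $Q=A^2\ominus\bar I$. Consider two conditions.*

**(L)** *For every $R>0$ and every $j$,*
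$$\inf_{f\in I}\ \sup_{\beta(x,z)\le R}|z_j-x_j-f(z)|\longrightarrow0\qquad\text{as }x\to\partial\Omega\text{ within }Z\cap\Omega .$$

**(F)** *Whenever a face $\Gamma$ contains a point $\xi\in Z$, we have $Z\cap\Gamma=\{\xi\}$, and no nonzero vector tangent to $\Gamma$ is annihilated by all $df(\xi)$, $f\in I$.*

*Then $Q$ is essentially normal if and only if (L) holds, and (F) implies (L). If $I$ is homogeneous, $Q$ is essentially normal if and only if (F) holds.*

In particular, essential normality does not depend on the weight, and it passes to larger ideals. Some special cases:

- On the ball the faces are points, so (F) always holds.
- The ideal of a linear subspace $V$ satisfies (F) exactly when $V\cap\partial\Omega$ contains no analytic disc.
- On a matrix ball of rank at least two, every ideal containing the $2\times2$ minors satisfies (F). The square of the ideal of these minors does not, and neither does the ideal of matrices of rank at most $\ell$ for $\ell\ge2$.

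For inhomogeneous ideals (F) is not necessary: $I=(z_1-1)$ on the bidisc gives $Q=0$.

Both theorems rest on the next one. In §2 we cover $\Omega$ by ellipsoids $B_a$, $a\in\Lambda$, adapted to the boundary. For a section $u$ of $\mathcal O^k/\mathcal F$ on $\Omega$, put
$$\|u\|_a=\inf\{\|F\|_{L^2(B_a,\mu)}:F\in\mathcal O(B_a)^k\text{ represents }u\}.$$

**Theorem C.** *In the setting of Theorem A or of Theorem B, $M=A^2\cap\mathcal F(\Omega)$. A section $u$ of $\mathcal O^k/\mathcal F$ on $\Omega$ has a representative $F\in A^2$ if and only if $\sum_a\|u\|_a^2<\infty$, and then*
$$\|P_QF\|^2\asymp\sum_{a\in\Lambda}\|u\|_a^2 .$$

Thus the closure of a radical polynomial ideal consists of all Bergman functions vanishing on its variety, which answers a question in [8, §4]. The second assertion is an exact $L^2$ extension theorem for singular and nonreduced subvarieties. Earlier extension theorems treat singular hypersurfaces [1] and nonreduced spaces with smooth transversal support [2].

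All our results concern Bergman norms. We prove nothing about Hardy or Drury–Arveson norms, so the Hardy space theorems cited above are not formally contained in Theorem B.

### Method

We follow the classical scheme of cohomology with bounds. Uniform division for polynomial modules, combined with point-dependent norms on a resolution, also drives [10]. Degreewise limits of ideals appear in [5], and localization in the Bergman metric in [25].

In [10] a high power of a positive line bundle absorbs the curvature of the point-dependent norms. Here there is no large parameter. We use instead a one-sided growth bound for the norms, which a weighted integral formula can absorb. A graph construction reduces analytic generators to polynomial ones without any loss.

We use the following standard results freely (see, for example, [7]):

- Oka's coherence theorem, Cartan's theorems A and B, and the Oka–Weil theorem;
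- flatness of $\mathcal O$ over $\mathbb C[z]$;
- closedness of sections of a coherent subsheaf of $\mathcal O^k$ under locally uniform limits;
- Hörmander's $L^2$ estimate for $\bar\partial$ on bounded convex sets.

Implied constants never depend on points of $\Omega$. The exponent $\kappa\ge1$ may increase from line to line.

## 2. Geometry

On each of our domains we construct Hermitian norms $|\cdot|_x$ on $\mathbb C^n$, continuous in $x\in\Omega$. They induce norms on forms. Write
$$B_x(r)=\{z:|z-x|_x<r\},\quad B_x=B_x(1),\quad v(x)=\operatorname{vol}B_x,\quad\rho_x(z)=1+|z-x|_x .$$
We need four properties.

**(T1)** $B_x(2)\subset\Omega$, and for $z\in B_x(2)$ we have $|\cdot|_z\asymp|\cdot|_x$ and $w(z)\asymp w(x)$.

**(T2)** $|u|_x\lesssim\rho_x(z)^\kappa|u|_z$ for all $x,z\in\Omega$ and $u\in\mathbb C^n$.

**(T3)** There is a smooth form $\eta=\sum\eta_j(\zeta,z)\,d\zeta_j$ on $\Omega\times\Omega$ such that
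$$|1+\langle\eta,z-\zeta\rangle|\lesssim\rho_\zeta(z)^{-1},\qquad|\eta|_\zeta+|\bar\partial_\zeta\eta|_\zeta\lesssim\rho_\zeta(z)^\kappa .$$
Here $\langle\cdot,\cdot\rangle$ is the bilinear pairing. For $\zeta$ in a compact set, $\eta$ is holomorphic in $z$ on a fixed neighbourhood of $\bar\Omega$.

**(T4)** For some $N_0$, the operator $g\mapsto\int_\Omega\rho_\zeta(\cdot)^{-N_0}g(\zeta)\,dV(\zeta)/v(\zeta)$ is bounded on $L^2(\mu)$.

### 2.1 Nets

Assume (T1), fix a small $c>0$, and let $0<r\le1$. An *$r$-net* is the set of centres of a maximal disjoint family of balls $B_a(cr)$. By (T1) the balls $B_a(r/2)$ cover $\Omega$. Comparing volumes, each $B_a(2r)$ meets fewer than $m_0$ others, where $m_0$ does not depend on $r$. So the cover is locally finite, and the net splits into $m_0$ *colours*, within each of which the balls $B_a(2r)$ are disjoint.

A *bump* on $B_a(r)$ is a function $\theta_a\in C_c^\infty(B_a(r))$ with $0\le\theta_a\le1$, equal to $1$ on $B_a(r/2)$, and satisfying $|d\theta_a|_z\lesssim1/r$. We fix a $1$-net $\Lambda$, bumps on its balls, and the partition of unity $\chi_a=\theta_a/\sum_b\theta_b$.

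### 2.2 Strongly pseudoconvex domains

There are a smooth strictly plurisubharmonic defining function $-\delta$ and a form $b=\sum b_j(\zeta,z)\,d\zeta_j$, smooth near $\bar\Omega\times\bar\Omega$ and holomorphic in $z$, such that $b(\zeta,\zeta)=-\partial\delta(\zeta)$ and
$$2\operatorname{Re}\Psi\ge\delta(\zeta)+\delta(z)+c|\zeta-z|^2,\qquad\Psi:=\delta(\zeta)+\langle b,\zeta-z\rangle .$$
On a strongly convex domain this is Taylor's formula. In general, pull back by a Fornæss embedding [19] and apply Hefer's lemma.

Since $b=-\partial\delta(\zeta)+O(|\zeta-z|)$, we have
$$|\Psi|\asymp D(\zeta,z):=\delta(\zeta)+\delta(z)+|\langle\partial\delta(\zeta),\zeta-z\rangle|+|\zeta-z|^2\asymp D(z,\zeta).$$
For a large constant $C_0$, put
$$|u|_x^2=C_0\Big(\frac{|\langle\partial\delta(x),u\rangle|^2}{\delta(x)^2}+\frac{|u|^2}{\delta(x)}\Big).$$
Then $v\asymp\delta^{n+1}$. Taylor's formula gives $|\delta(z)-\delta(x)|\le\delta(x)/2$ on $B_x(2)$, and
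$$\rho_x(z)\lesssim\frac{D(x,z)}{\delta(x)}\lesssim\rho_x(z)^2,\qquad|z-x|\lesssim\delta(x)^{1/2}\rho_x(z).\tag{1}$$
Comparing $\partial\delta(x)$ with $\partial\delta(z)$ gives
$$|u|_x\lesssim\Big(\frac{\delta(z)}{\delta(x)}+\frac{|z-x|\,\delta(z)^{1/2}}{\delta(x)}+\frac{\delta(z)^{1/2}}{\delta(x)^{1/2}}\Big)|u|_z .$$
This proves (T1) and (T2).

For (T3) take $\eta=b/\Psi$, so that $1+\langle\eta,z-\zeta\rangle=\delta(\zeta)/\Psi$. At $\zeta$ we have $|\partial\delta|_\zeta\lesssim\delta$, and $|\omega|_\zeta\lesssim\delta^{1/2}|\omega|$ for every covector $\omega$. Hence
$$|b|_\zeta+|\bar\partial_\zeta b|_\zeta+|\bar\partial_\zeta\Psi|_\zeta\lesssim\delta(\zeta)\rho_\zeta(z),$$
and (T3) follows from (1).

Using $\delta(\zeta)$ and $\operatorname{Im}\langle\partial\delta(z),\zeta-z\rangle$ as two of the real coordinates, the integral of $\delta^{-a}$ over $\{D(z,\cdot)\le t\}$ is $O(t^{n+1-a})$ for $0\le a<1$. Dyadic summation gives the usual estimate
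$$\int_\Omega\frac{\delta(\zeta)^{-a}}{D(z,\zeta)^{s}}\,dV(\zeta)\lesssim\delta(z)^{n+1-a-s}\qquad(0\le a<1,\ a+s>n+1).$$
Schur's test with the function $\delta^{-1/2}$ now shows that
$$\delta(z)^{-\vartheta}D(z,\zeta)^{-n-1+\vartheta}\ \text{ is the kernel of a bounded operator on }L^2\text{ for }0\le\vartheta<\tfrac12.\tag{2}$$
By (1), the case $\vartheta=0$ gives (T4) with $N_0=2n+2$.

### 2.3 Bounded symmetric domains

Let $\nu_x$ be the norm whose closed unit ball is
$$U_x=\{u:x+\lambda u\in\bar\Omega\text{ for all }|\lambda|\le1\}.$$
Scaling the John ellipsoid of $U_x$ gives Hermitian norms with $8\nu_x\le|\cdot|_x\lesssim\nu_x$.

Let $z\ne x$ and $s=\nu_x(z-x)$. Then $y=x-(z-x)/s$ lies in $\bar\Omega$, and $x=(z+sy)/(1+s)$. By convexity $U_x\supset(1+s)^{-1}U_z$, which is (T2). If $s<1$, then also $U_z\supset(1-s)U_x$. This proves (T1) apart from the assertion about $w$.

The polynomial $\Delta_i(\cdot,x)$ has degree at most the rank $r_i$ and has no zeros in $\Omega$. Factoring it on the complex line through $x$ and $z$ gives
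$$(1-s)_+^{r_i}\le\frac{|\Delta_i(z,x)|}{\Delta_i(x,x)}\le(1+s)^{r_i}.\tag{3}$$
Applying this also with $x$ and $z$ interchanged gives $w(z)\asymp w(x)$ on $B_x(2)$.

By the Hahn–Banach theorem, $\nu_x(u)=\max|\ell(u)|$ over the complex linear forms $\ell$ with $\operatorname{Re}\ell(\cdot-x)\le1$ on $\Omega$. Choose $\ell_1,\dots,\ell_n$ among these with determinant of maximal modulus. Cramer's rule gives $\nu_x\le\sum|\ell_j|$. Therefore
$$\Phi_x(z)=\prod_{j=1}^n\big(2-\ell_j(z-x)\big)\quad\text{satisfies}\quad|\Phi_x|\gtrsim\rho_x\ \text{ on }\bar\Omega .$$
Put
$$\eta=-\sum_{a\in\Lambda}\frac{\chi_a(\zeta)}{\Phi_a(z)}\sum_j\Big(\int_0^1(\partial_j\Phi_a)(\zeta+t(z-\zeta))\,dt\Big)d\zeta_j .$$
Then $1+\langle\eta,z-\zeta\rangle=\sum_a\chi_a(\zeta)\Phi_a(\zeta)/\Phi_a(z)$. In affine coordinates making $B_a$ the unit ball, $\Phi_a$ has degree $n$ and bounded coefficients. This proves (T3).

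We recall some facts from [17, 21]. The reproducing kernel of $A^2$ is $K=c\prod\Delta_i^{-\gamma_i-g_i}$, where $g_i$ is the genus. The measure $d\iota=K(z,z)\,d\mu$ and the function
$$k(z,\zeta)=\frac{|K(z,\zeta)|}{K(z,z)^{1/2}K(\zeta,\zeta)^{1/2}}>0$$
are invariant under the transitive, centre-free semisimple group $\operatorname{Aut}_0(\Omega)$. Moreover $K(z,z)\to\infty$ at $\partial\Omega$, and $\beta(0,z)\lesssim1+|\log K(z,z)|$.

**Lemma 1.** *The kernel $(1+\beta(z,\zeta))|K(z,\zeta)|$ defines a bounded operator on $L^2(\mu)$.*

*Proof.* The operator is unitarily equivalent to the one on $L^2(\iota)$ with the invariant kernel $(1+\beta)k$. This is convolution with a constant multiple of $(1+\beta(0,z))K(z,z)^{-1/2}$. Since all $\gamma_i>-1$, that function lies in $L^q(\iota)$ for some $q\in(1,2)$. By the Kunze–Stein theorem [6], convolution with it is bounded on $L^2$. ∎

The function $K(\zeta,\zeta)w(\zeta)$ is a constant multiple of the unweighted Bergman kernel on the diagonal. Testing that kernel on $\Phi_\zeta^{-n-1}$ shows $K(\zeta,\zeta)w(\zeta)\gtrsim1/v(\zeta)$. With (3), this gives
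$$|K(z,\zeta)|\,w(\zeta)\gtrsim\rho_\zeta(z)^{-N_0}/v(\zeta)$$
for large $N_0$. So Lemma 1 implies (T4).

## 3. Uniform local division

Let $\mathcal P_i$ denote the polynomials of degree at most $i$.

**Lemma 2.** *Given $n,k,m$, there are $m',\varepsilon,C$ with the following property. Let $J\subset\mathbb C[z]^k$ be any submodule generated in degrees at most $m$. Let $f$ be a section of $\mathcal OJ$ on the unit ball $\mathbb B$ with $|f|\le1$. Then on $\varepsilon\mathbb B$ we can write $f$ as a finite sum $\sum a_jp_j$, with $a_j$ holomorphic and*
$$p_j\in J\cap\mathcal P_{m'}^k,\qquad\sup_{\mathbb B}|p_j|\le1,\qquad\sum_j\sup_{\varepsilon\mathbb B}|a_j|\le C.$$

*Proof.* Otherwise, choose $J_\nu$ for which the conclusion fails with $(m',\varepsilon,C)=(\nu,1/\nu,\nu)$. Pass to a subsequence along which $J_\nu\cap\mathcal P_i^k$ converges in a Grassmannian to a space $L_i$, for every $i$.

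We have $\mathcal P_1L_i\subset L_{i+1}$. So homogenization makes $\bigoplus L_i$ a graded submodule of $\mathbb C[z_0,\dots,z_n]^k$. It is finitely generated, and hence there is $t\ge m$ with $L_{t+i}=\mathcal P_iL_t$ for all $i\ge0$. Choose bases $p^\nu$ of $J_\nu\cap\mathcal P_t^k$ converging to a basis $p$ of $L_t$, and view them as $k\times l$ matrices. The columns of $p^\nu$ generate $J_\nu$.

Let $\sigma$ be an $l\times l'$ polynomial matrix, of degree at most $i$ say, whose columns generate the relations among the columns of $p$. The linear map $p^\nu:\mathcal P_i^l\to\mathcal P_{t+i}^k$ takes values in $J_\nu$. For large $\nu$ its rank is thus at most $\dim L_{t+i}$, which is the rank of the limit map. So the ranks eventually agree and the kernels converge. Consequently there are polynomial matrices $\sigma^\nu\to\sigma$ with $p^\nu\sigma^\nu=0$.

The sequence $\mathcal O^{l'}\xrightarrow{\sigma}\mathcal O^l\xrightarrow{p}\mathcal O^k$ is exact and extends near $0$ to a finite free resolution. Douady's theorem on privileged neighbourhoods [11, §7] gives a compact polycylinder $W\subset\mathbb B$, with $0$ in its interior, such that
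$$A(W)^{l'}\xrightarrow{\ \sigma\ }A(W)^l\xrightarrow{\ p\ }A(W)^k$$
is exact and $p$ has closed range. Here $A(W)$ is the Banach space of continuous functions on $W$ that are holomorphic inside. By the open mapping theorem, each $a\in A(W)^l$ can be written
$$a=\sigma b+a',\qquad\|a'\|\le C_1\|pa\|,\quad\|b\|\le C_1\|a\| .$$

Let $f$ be a section of $\mathcal OJ_\nu$ on $\mathbb B$ with $|f|\le1$. By Cartan's theorem B, $f=p^\nu a$ for some $a\in A(W)^l$. Then $a-\sigma^\nu b$ is another solution, and
$$\|a-\sigma^\nu b\|\le C_1+C_1\big(\|p-p^\nu\|+\|\sigma-\sigma^\nu\|\big)\|a\| .$$
For large $\nu$ the right side is at most $C_1+\|a\|/2$. Iterating gives a solution of norm at most $2C_1+1$. So the conclusion holds for all large $\nu$ with fixed constants, a contradiction. ∎

The class of modules in Lemma 2 is invariant under affine maps of $\mathbb C^n$ and linear maps of $\mathbb C^k$. The lemma therefore holds **uniformly for all ellipsoids and all norms on $\mathbb C^k$**. (By John's theorem, every norm is uniformly equivalent to a Hermitian one.)

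For analytic generators we first need a crude estimate.

**Lemma 3.** *Let $\Omega$ be strongly pseudoconvex and $T$ a matrix holomorphic near $\bar\Omega$. There is $L$ with the following property. Let $B\subset\Omega$ be a Hermitian ellipsoid with shortest semiaxis $t$, and let $f$ be a section of $\operatorname{im}T$ on $B$ with $|f|\le1$. Then $f=Th$ on the concentric ellipsoid $\frac12B$, with $h$ holomorphic and $|h|\lesssim t^{-L}$.*

*Proof.* On a neighbourhood $U$ of $\bar\Omega$, extend $T_1=T$ to an exact sequence of holomorphic matrices $T_1,\dots,T_{n+2}$. By Malgrange's theorems [22, Ch. VI], the sequence stays exact on $C^\infty(U)$ and every $T_j$ has closed range there. The open mapping theorem gives, for each $s$, an $s'$ such that any $g$ in the range of $T_j$ with support in $\Omega$ has a preimage with $C^s(\bar\Omega)$ norm $\lesssim\|g\|_{C^{s'}}$.

Apply this successively, with cutoffs between a fixed finite chain of shrinkings of $B$, and choose the orders of differentiability backwards from the last step. Cutoffs and Cauchy estimates cost only powers of $1/t$. On $\frac34B$ we obtain smooth $(0,j-1)$-forms $h_j$, $1\le j\le n+1$, bounded by a fixed power of $1/t$, with
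$$T_1h_1=f,\qquad T_{j+1}h_{j+1}=\bar\partial h_j .$$
Each step is possible because $T_j\bar\partial h_j=0$.

Put $u_{n+2}=0$. For $j=n+1,\dots,2$ in turn, the form $h_j-T_{j+1}u_{j+1}$ is $\bar\partial$-closed. Solve $\bar\partial u_j=h_j-T_{j+1}u_{j+1}$ on $\frac34B$ with Hörmander's estimate. Then $h=h_1-T_2u_2$ is holomorphic, $Th=f$, and the $L^2$ norm of $h$ is bounded by a power of $1/t$. The mean value inequality finishes the proof. ∎

Call a finite-dimensional space $E$ *tempered* if it carries norms $|\cdot|_x$, Borel in $x\in\Omega$, such that
$$|e|_z\lesssim\rho_x(z)^\kappa|e|_x\qquad(x,z\in\Omega).\tag{4}$$
By (T1), $|e|_z\asymp|e|_x$ for $z\in B_x$. The $L^2$ norm of an $E$-valued function or form $\alpha$ is $(\int|\alpha(z)|_z^2\,d\mu)^{1/2}$.

Let $\mathcal R=\mathcal O(\bar\Omega)$ in the strongly pseudoconvex case and $\mathcal R=\mathbb C[z]$ in the symmetric case. A subsheaf of $\mathcal O\otimes E$ is *admissible* if it is generated by finitely many elements of $\mathcal R\otimes E$.

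**Proposition 4.** *Let $E$ be tempered and $\mathcal G\subset\mathcal O\otimes E$ admissible. There is a tempered space $E'$, consisting of $\mathcal R$-linear combinations of the generators, whose evaluation map $\tau(z)e=e(z)$ has these properties.*

1. *$|\tau(z)e|_z\le|e|_z$.*
2. *For each $r\in(0,1]$ there are $r'\in(0,r]$ and $C_r$ such that, for every $x$, each $f\in\mathcal G(B_x(r))$ equals $\tau g$ on $B_x(r')$, where $g$ is holomorphic, $E'$-valued, and*
$$\|g\|_{L^2(B_x(r'))}\le C_r\|f\|_{L^2(B_x(r))}.$$
3. *The sheaf $\ker\tau\subset\mathcal O\otimes E'$ is admissible.*

*Proof.* We first find a finite-dimensional $E'$ and an exponent $N$, both independent of $x$ and $r$, with the following property. Every $f\in\mathcal G(B_x(r))$ with $\sup|f|_x\le1$ can be written on $B_x(r')$ as
$$f=\sum a_je_j,\qquad\sum\sup|a_j|\lesssim_r1,\qquad e_j\in E',\qquad|e_j(z)|_x\lesssim_r\rho_x(z)^N\quad(z\in\Omega).\tag{5}$$

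A polynomial of degree at most $m'$ that is bounded by $1$ on $B_x(r)$ is $O_r(\rho_x^{m'})$ everywhere. So for polynomial generators (5) follows from Lemma 2, with $E'$ the part of degree at most $m'$ of the module they generate.

In the strongly pseudoconvex case, let $T(z):\mathbb C^l\to E$ be the matrix of generators and write $\delta=\delta(x)$. Fix a reference norm on $E$. Comparison with a fixed base point in (4) gives $\delta^\kappa|e|\lesssim|e|_x\lesssim|e|$. By Lemma 3 there is an integer $L$, independent of $x$ and $r$, such that
$$f=Th\ \text{ on }B_x(r/2),\qquad|h|\lesssim_r\delta^{-L}.$$
Let $T^x$ be the Taylor polynomial of $T$ at $x$ of degree $2L$. By (1),
$$|T(z)-T^x(z)|\lesssim|z-x|^{2L}\lesssim\delta^L\rho_x(z)^{2L}\qquad(z\in\Omega).\tag{6}$$

Consider the graph module $\{(p,T^xp):p\in\mathbb C[z]^l\}$, which is generated in degrees at most $2L$. Give $\mathbb C^l\oplus E$ the norm $\delta^L|\xi|+|e|_x$. By (6), the section $(h,T^xh)$ is $O_r(1)$ on $B_x(r/2)$. Lemma 2 therefore gives $h=\sum a_jp_j$ on $B_x(\varepsilon r/2)$, with $\sum\sup|a_j|\lesssim_r1$, $\deg p_j\le m'$, and
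$$\delta^L|p_j(z)|+|T^x(z)p_j(z)|_x\lesssim_r\rho_x(z)^{m'}.$$
Put $e_j=Tp_j$. Then $f=\sum a_je_j$ exactly, and (6) gives $|e_j|_x\lesssim_r\rho_x^{m'+2L}$ on $\Omega$. This proves (5) with $E'=T\mathcal P_{m'}^l$.

In both cases, define norms on $E'$ by
$$|e|_x=\sup_{y\in\Omega}|e(y)|_x\,\rho_x(y)^{-N}.$$
By (T2), $\rho_x(y)\lesssim\rho_x(z)^\kappa\rho_z(y)$. Together with (4) for $E$, this shows that $E'$ is tempered. Property 1 is immediate. Property 2 follows from (5) on $B_x(r/2)$, the mean value inequality and (T1). Property 3 follows from Noetherianity and flatness when $\mathcal R=\mathbb C[z]$. In the other case it follows from coherence and Cartan's theorem A on a Stein neighbourhood of $\bar\Omega$. ∎

## 4. The $\bar\partial$-equation with tempered coefficients

**Proposition 5.** *Let $E$ be tempered. For $q\ge1$, every $\bar\partial$-closed $E$-valued $(0,q)$-form in $L^2$ is $\bar\partial$ of a form in $L^2$. Also, $\mathcal O(\bar\Omega)\otimes E$ is dense in the space $A^2(E)$ of holomorphic $E$-valued functions in $L^2$.*

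*Proof.* Put $G=1+\langle\eta,z-\zeta\rangle$ and $s=\sum_a\chi_a(\zeta)\,\partial_\zeta|\zeta-z|_a^2$. Let $\bar\partial$ act in both variables, and for now measure all differentials in $|\cdot|_\zeta$. Then
$$\langle s,\zeta-z\rangle\asymp|\zeta-z|_\zeta^2,\qquad|s|_\zeta\lesssim|\zeta-z|_\zeta,\qquad|\bar\partial s|_\zeta\lesssim\rho_\zeta(z).$$

We use the weighted Koppelman formula of Berndtsson and Andersson [4]. For each integer $N\ge n$ there are constants $c_j$ such that the kernels
$$\mathcal K=\sum_{j=0}^{n-1}c_j\,G^{N-j}\,\frac{(\bar\partial\eta)^j\wedge s\wedge(\bar\partial s)^{n-1-j}}{\langle s,\zeta-z\rangle^{n-j}},\qquad\Pi=c_n\,G^{N-n}(\bar\partial\eta)^n,$$
integrated in $\zeta$, satisfy
$$\alpha=\pm\bar\partial\mathcal K\alpha\pm\mathcal K\bar\partial\alpha+\Pi\alpha\tag{7}$$
for smooth compactly supported $(0,q)$-forms. The kernels are scalar, so (7) also holds for $E$-valued forms. Since $\eta$ is holomorphic in $z$, we have $\Pi\alpha=0$ when $q\ge1$.

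By (T2) and (4), measuring the output in $|\cdot|_z$ instead of $|\cdot|_\zeta$ costs a fixed power of $\rho_\zeta(z)$. By (T3), the powers of $G$ absorb this when $N$ is large. Hence
$$|\mathcal K\alpha(z)|_z+|\Pi\alpha(z)|_z\lesssim\int_\Omega\Big(\rho_\zeta(z)^{-N_0}+\mathbf 1_{B_\zeta}(z)\,|z-\zeta|_\zeta^{1-2n}\Big)|\alpha(\zeta)|_\zeta\,\frac{dV(\zeta)}{v(\zeta)} .$$
The first term is bounded on $L^2(\mu)$ by (T4). The second is bounded by (T1) and Schur's test. So $\mathcal K$ and $\Pi$ are bounded on $L^2$.

Let $\alpha\in L^2$ be $\bar\partial$-closed, and let $\psi_i$ be the partial sums of $\sum\chi_a$. By mollification, (7) applies to $\psi_i\alpha$. The norms $|d\psi_i|_z$ are uniformly bounded, and $\psi_i$ is eventually $1$ on each compact set. Thus $\psi_i\alpha\to\alpha$ and $\bar\partial(\psi_i\alpha)\to0$ in $L^2$.

For $q\ge1$ we obtain $\alpha=\pm\bar\partial\mathcal K\alpha$. For $q=0$ we obtain $\alpha=\lim\Pi(\psi_i\alpha)$, and each $\Pi(\psi_i\alpha)$ is holomorphic near $\bar\Omega$. ∎

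## 5. Proof of Theorem C

We organize the gluing as sheaf cohomology on a compactification of $\Omega$. Let $\mathcal A$ be the algebra of smooth functions $\chi$ on $\Omega$ with $\sup_z(|\chi|+|d\chi|_z)<\infty$, and let $X$ be the spectrum of its uniform closure. Then $X$ is compact Hausdorff and contains $\Omega$ as a dense open subset. Since $\mathcal A$ is stable under smooth functional calculus, it contains partitions of unity subordinate to every finite open cover of $X$.

**Lemma 6.**

1. *Let $U$ be a neighbourhood of $\xi\in X$. There are $Y\subset\Omega$ and $r\in(0,1]$ such that the balls $B_y(r)$, $y\in Y$, are disjoint and lie in $U$. Moreover, for every $0<r'\le r$, the set $\bigcup_yB_y(r')$ contains $V\cap\Omega$ for some neighbourhood $V$ of $\xi$.*
2. *Every sheaf of abelian groups on $X$ has vanishing cohomology in degrees at least $m_0$.*

*Proof.* (1) Take an ultrafilter on $\Omega$ converging to $\xi$. It contains $\bigcup B_a(1/2)$, with $a$ running through one colour of $\Lambda$. Write the points of this union as $A_a(u)$, where $A_a$ is an affine map of $\mathbb B$ onto $B_a$. Along the ultrafilter, $u$ tends to some $u_0$ with $|u_0|\le1/2$. Each function in $\mathcal A$ is uniformly Lipschitz in $u$, so $A_a(u_0)\to\xi$ as well.

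Choose a real $\chi\in\mathcal A$ supported in $U$ with $\chi(\xi)=1$. Let $Y$ be the set of those points $A_a(u_0)$ at which $\chi>1/2$. Then $\xi\in\bar Y$. For small $r$, each ball $B_y(r)$ lies in $U$ and in the corresponding $B_a$, so these balls are disjoint. The sum of bumps on the $B_y(r')$ belongs to $\mathcal A$ and equals $1$ at $\xi$. Take for $V$ the set where it is positive.

(2) Let $(\psi_i)$ be a partition of unity in $\mathcal A$ subordinate to a given finite open cover. For small $r$, each ball $B_a(r)$ of an $r$-net lies in some set $\{\psi_{i(a)}>0\}$. Let $\theta_{c,i}$ be the sum of the bumps on those balls that have colour $c$ and $i(a)=i$.

The open sets $\{\theta_{c,i}>0\}\subset X$ cover $X$ and refine the given cover. Since $\theta_{c,i}\theta_{c,i'}=0$ for $i\ne i'$, no point lies in more than $m_0$ of them. So Čech cohomology vanishes in degrees at least $m_0$, and on a compact Hausdorff space it equals sheaf cohomology. ∎

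For admissible $\mathcal G\subset\mathcal O\otimes E$, define a sheaf $\widehat{\mathcal G}$ on $X$ as follows. Its sections over $U$ are the $f\in\mathcal G(U\cap\Omega)$ such that every point of $U$ has a neighbourhood $V$ with $f\in L^2(V\cap\Omega)$. By compactness, its global sections are the $L^2$ sections of $\mathcal G$ on $\Omega$. Write $\widehat{\mathcal O}_E$ when $\mathcal G=\mathcal O\otimes E$.

**Proposition 7.** *$H^q(X,\widehat{\mathcal G})=0$ for every tempered $E$, every admissible $\mathcal G$, and every $q\ge1$.*

*Proof.* Consider the sheaves on $X$ of $E$-valued $(0,q)$-forms $\alpha$ such that $\alpha$ and $\bar\partial\alpha$ are locally $L^2$ in the same sense. They are $\mathcal A$-modules, hence fine.

They form a resolution of $\widehat{\mathcal O}_E$. Indeed, take a germ of a closed form of positive degree, and solve $\bar\partial$ separately on each of the disjoint balls of Lemma 6(1). After affine normalization, (T1) and Hörmander's estimate give the same constant on all of these balls. The solutions thus define an $L^2$ germ. Proposition 5 now gives $H^q(X,\widehat{\mathcal O}_E)=0$ for $q\ge1$.

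For general $\mathcal G$, take $E'$ and $\tau$ from Proposition 4, and put $\mathcal G'=\ker\tau$. Applying property 2 on each of the balls of Lemma 6(1) shows that
$$0\to\widehat{\mathcal G'}\to\widehat{\mathcal O}_{E'}\xrightarrow{\ \tau\ }\widehat{\mathcal G}\to0\tag{8}$$
is exact. Thus $H^q(X,\widehat{\mathcal G})\cong H^{q+1}(X,\widehat{\mathcal G'})$ for $q\ge1$. Since $\mathcal G'$ is again admissible, we may repeat this $m_0$ times and apply Lemma 6(2). ∎

*Proof of Theorem C.* Take $E=\mathbb C^k$ with its constant norm, and $\mathcal G=\mathcal F$. By (8) and Proposition 7, the bounded map $\tau:A^2(E')\to A^2\cap\mathcal F(\Omega)$ is onto. It sends the dense subspace $\mathcal O(\bar\Omega)\otimes E'$ into $M$. Hence $A^2\cap\mathcal F(\Omega)\subset M$. The reverse inclusion holds because $\mathcal F(\Omega)$ is closed under locally uniform limits.

Let $\mathcal H$ be the space of sections $u$ of $\mathcal O^k/\mathcal F$ with $\sum\|u\|_a^2<\infty$. By the same closure property, it is a closed subspace of the Hilbert direct sum of the local quotient spaces. The natural map $A^2\to\mathcal H$ is bounded, since the $B_a$ have bounded overlap, and its kernel is $M$.

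Let $u\in\mathcal H$. For each colour $c$, the minimal local representatives of $u$ form an $L^2$ holomorphic function $F_c$ on the disjoint union of the balls $B_a$ of that colour. Let $V_c\subset X$ be the set where the sum of the corresponding bumps is positive. The $V_c$ cover $X$, and $F_c-F_{c'}\in\widehat{\mathcal F}(V_c\cap V_{c'})$.

So the $F_c$ define a global section of $\widehat{\mathcal O}_E/\widehat{\mathcal F}$. As $H^1(X,\widehat{\mathcal F})=0$, this section lifts to some $F\in A^2$, which represents $u$. Thus $A^2/M\to\mathcal H$ is a bounded bijection, and its inverse is bounded. ∎

We record the consequence used in both remaining proofs. Let $\Lambda_Z=\{a\in\Lambda:B_a\cap Z\ne\emptyset\}$. Let $\varphi$ be bounded and continuous, and let $g\in L^2\ominus Q$. Then $Pg\in M$. So the holomorphic function
$$F_a:=P(\varphi g)-\varphi(a)Pg=[P,\varphi]g+(\varphi-\varphi(a))Pg$$
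has the same class modulo $\mathcal F$ as $P(\varphi g)$. Theorem C gives
$$\|P_Q(\varphi g)\|^2\lesssim\sum_{a\in\Lambda_Z}\|F_a\|_{L^2(B_a)}^2 ,\tag{9}$$
with a constant independent of $\varphi$ and $g$.

## 6. Proof of Theorem A

**Lemma 8.** *$\sum_{a\in\Lambda_Z}\delta(a)^s<\infty$ for every $s>d$.*

*Proof.* The set $Z$ is analytic in a neighbourhood of $\bar\Omega$. Only finitely many of its irreducible components meet $\Omega$. Let $Y$ be one of them, of dimension $e\le d$. It suffices to show that, for small $t$, there are $O(t^{-e})$ points $a\in\Lambda$ with $t\le\delta(a)<2t$ and $B_a\cap Y\ne\emptyset$. This is clear if $e=0$.

The functions $u_t=-\delta+\sqrt{\delta^2+t^2}$ are convex increasing functions of $-\delta$. So they are plurisubharmonic near $\bar\Omega$, and they are uniformly bounded there. Where $\delta\asymp t$, the Levi form of $u_t$ on a vector $\xi$ is at least a constant times
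$$|\xi|^2+t^{-1}|\langle\partial\delta,\xi\rangle|^2\asymp t\,|\xi|_z^2 .$$
Apply Lelong's lower bound for the volume of an analytic set, in the Euclidean structure $|\cdot|_a$. For each $a$ being counted, it gives
$$\int_{Y\cap B_a(2)}(i\partial\bar\partial u_t)^e\gtrsim t^e .$$
The Chern–Levine–Nirenberg inequality for the closed positive current $[Y]$ gives $\int_{Y\cap\Omega}(i\partial\bar\partial u_t)^e\lesssim1$. (See [7, Ch. III] for both inequalities.) The balls $B_a(2)$ have bounded overlap, so the count follows. ∎

Let $\varphi$ be Lipschitz and $0<\vartheta<1/2$. By Fefferman's theorem [18], the Bergman kernel is $O(D^{-n-1})$. Also $|\varphi(z)-\varphi(\zeta)|\lesssim D^{1/2}\lesssim D^\vartheta$. So (2) shows that $\delta^{-\vartheta}[P,\varphi]$ is bounded on $L^2$.

On $B_a(2)$ we have $|\varphi-\varphi(a)|\lesssim\delta(a)^{1/2}$. Therefore
$$W:L^2\ominus Q\to\bigoplus_{a\in\Lambda_Z}A^2(B_a(2)),\qquad Wg=\big(\delta(a)^{-\vartheta}F_a\big)_a,$$
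is bounded. Let $R_a:A^2(B_a(2))\to A^2(B_a)$ be restriction. Its singular values are $2^{-n-|\alpha|}$, $\alpha\in\mathbb N^n$, each repeated $k$ times. By Lemma 8,
$$R=\bigoplus_{a\in\Lambda_Z}\delta(a)^\vartheta R_a\in\mathcal S_{2p}\qquad\text{whenever }2p\vartheta>d .$$

Inequality (9) says that $\|P_Q(\varphi g)\|\lesssim\|RWg\|$. Given $p>d$, choose $\vartheta$ close to $1/2$. Then $P_Q\varphi(1-P_Q)\in\mathcal S_{2p}$. Applying this to $\bar\varphi$ and taking adjoints gives $[P_Q,\varphi]\in\mathcal S_{2p}$. Hence
$$S_\varphi S_\psi-S_{\varphi\psi}=-P_Q\varphi(1-P_Q)\psi|_Q\in\mathcal S_p,$$
and so $[S_\varphi,S_\psi]\in\mathcal S_p$.

The case $\mathcal F=0$ gives $[P,\varphi]\in\mathcal S_{2p}$ for $p>n$. Since $P_M=P-P_Q$, the assertions for $M$ follow in the same way. ∎

## 7. Proof of Theorem B

Write $S_j=S_{z_j}$.

### Essential normality implies (L)

For $x\in Z\cap\Omega$, the normalized reproducing kernel $k_x$ lies in $Q$, and $(S_j-x_j)^*k_x=0$. As $x\to\partial\Omega$, $k_x$ tends weakly to $0$, because $K(x,x)\to\infty$ and bounded functions are dense in $A^2$. So $u_x=(S_j-x_j)k_x$ satisfies
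$$\|u_x\|^2=\big([S_j^*,S_j]k_x,\,k_x\big)\longrightarrow0 .$$
We have $(z_j-x_j)k_x-u_x\in\bar I$, and $1/k_x$ is a locally uniform limit of polynomials on $\Omega$. Hence $z_j-x_j-u_x/k_x$ is a locally uniform limit of elements of $I$. For $\beta(x,z)\le R$, the invariance and positivity of $k(z,x)$ give
$$|u_x(z)/k_x(z)|\le\|u_x\|/k(z,x)\le C_R\|u_x\| .$$
This proves (L).

### (L) implies essential normality

Each $B_a$ has $\beta$-diameter at most $1$, since $|\cdot|_a\ge8\nu_a$. Fix $\varepsilon\in(0,1)$. The implied constants below do not depend on it.

Put $R=1+\operatorname{diam}(\Omega)/\varepsilon$, where the diameter is Euclidean. Choose a compact $H\subset\Omega$ such that the infimum in (L) is less than $\varepsilon$ for all $j$ and all $x\in Z':=(Z\cap\Omega)\setminus H$. Then
$$|x_j-y_j|\le\varepsilon+\varepsilon\beta(x,y)\qquad(x,y\in Z').$$
When $\beta(x,y)\le R$, this follows by evaluating at $y$ in (L). Otherwise it follows from the choice of $R$.

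For $h=\operatorname{Re}z_j$ or $h=\operatorname{Im}z_j$, define
$$\tilde h(z)=\min\Big\{\sup_\Omega h,\ \inf_{y\in Z'}\big(h(y)+\varepsilon\beta(z,y)\big)\Big\}.$$
This function is bounded by $\sup|h|$, is $\varepsilon$-Lipschitz for $\beta$, and satisfies $h-\varepsilon\le\tilde h\le h$ on $Z'$. Combining real and imaginary parts gives uniformly bounded $2\varepsilon$-Lipschitz functions $\varphi_j$ with $|\varphi_j-z_j|\le2\varepsilon$ on $Z'$.

By Lemma 1, $\|[P,\varphi_j]\|\lesssim\varepsilon$. Applying (9) to $\varphi_j$ and $\bar\varphi_j$ gives $\|[P_Q,\varphi_j]\|\lesssim\varepsilon$. Hence
$$\|[S_{\varphi_i},S_{\varphi_j}^*]\|\lesssim\varepsilon^2.\tag{10}$$

We now compare $S_j$ with $S_{\varphi_j}$. For $u\in Q$ we have $(S_j-S_{\varphi_j})u=P_QF$, where
$$F=P\big((z_j-\varphi_j)u\big)=(z_j-\varphi_j)u-[P,\varphi_j]u .$$
Suppose $B_a$ contains a point $x\in Z'$. Choose $f\in I$ with $|z_j-x_j-f|<\varepsilon$ on $B_a$. Then $|z_j-\varphi_j-f|\le5\varepsilon$ on $B_a$, so
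$$\|F-fu\|_{L^2(B_a)}\le5\varepsilon\|u\|_{L^2(B_a)}+\|[P,\varphi_j]u\|_{L^2(B_a)} .$$
Every other ball $B_a$ with $a\in\Lambda_Z$ meets $H$. There are finitely many of them, so their union $H'$ is relatively compact in $\Omega$. Theorem C gives
$$\|(S_j-S_{\varphi_j})u\|\lesssim\varepsilon\|u\|+\|F\|_{L^2(H')} .$$

The map $u\mapsto F|_{H'}$ is compact, by Montel's theorem. So $S_j-S_{\varphi_j}$ has essential norm $O(\varepsilon)$. By (10), $[S_i,S_j^*]$ also has essential norm $O(\varepsilon)$. Since $\varepsilon$ is arbitrary, it is compact.

### (F) implies (L)

It suffices to verify (L) along a subsequence of any sequence $x^\nu\in Z\cap\Omega$ converging to a point $\xi\in\partial\Omega$. Let $\Gamma$ be the face containing $\xi$. Choose automorphisms $g_\nu$ with $g_\nu(0)=x^\nu$. After passing to a subsequence, they converge locally uniformly to a holomorphic map $\pi:\Omega\to\bar\Omega$ with $\pi(0)=\xi$. By convexity and the maximum principle $\pi(\Omega)\subset\partial\Omega$, and so $\pi(\Omega)\subset\Gamma$.

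By (F) and Nakayama's lemma, $I\mathcal O_\Gamma$ is the ideal sheaf of the point $\xi$. Since $\Gamma$ is convex, Cartan's theorem B and the Oka–Weil theorem show that $z_j-\xi_j$ is a locally uniform limit on $\Gamma$ of elements of $I$.

Let $D_R=\{z:\beta(0,z)\le R\}$, a compact set. Given $\varepsilon>0$, choose $f\in I$ with $|z_j-\xi_j-f|<\varepsilon$ on $\pi(D_R)$. For large $\nu$, continuity gives $|z_j-x_j^\nu-f|<2\varepsilon$ on $g_\nu(D_R)=\{z:\beta(x^\nu,z)\le R\}$. This is (L).

### (L) implies (F) for homogeneous ideals

Let $\xi\in Z\cap\Gamma$, and let $H\subset\Gamma$ be compact. For $0<t<1$, the map $z\mapsto tz$ sends $\Gamma$ holomorphically into $\Omega$. It does not increase Kobayashi distances, so there is $R$ with $\beta(t\xi,tz)\le R$ for all $z\in H$ and all $t$.

By homogeneity $t\xi\in Z$. So (L) gives $f_t\in I$ with
$$\sup_{z\in H}|t(z_j-\xi_j)-f_t(tz)|\longrightarrow0\qquad(t\to1).$$
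Again by homogeneity, $f_t(t\,\cdot)\in I$. Thus every $z_j-\xi_j$ is a locally uniform limit on $\Gamma$ of elements of $I$.

It follows that every zero of $I$ in $\Gamma$ equals $\xi$. It also follows that a vector tangent to $\Gamma$ and annihilated by all $df(\xi)$, $f\in I$, is annihilated by every $dz_j$, and hence is zero. This is (F), and the proof of Theorem B is complete. ∎
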